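\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cone}{\mathcal C}
\newcommand{\dv}{\operatorname{div}_\tau}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[]{On the evolution of cones\\ by the skew mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The skew mean curvature flow models the motion of a vortex membrane in an ideal fluid. It is a quasilinear Schr\"odinger equation that reduces, for curves, to the binormal flow. We study it for conical initial surfaces in $\R^4$, which are invariant under scaling and lie outside the known well-posedness theory. Our main result is that the cone over any rectifiable Jordan curve is the initial datum of a self-similar solution, whose profile is a proper analytic branched immersion of the plane. Neither smallness nor symmetry is assumed. For smooth curves the profile is embedded near infinity, and its Willmore energy per logarithmic scale has a limit. For nearly flat smooth cones it is embedded everywhere, which yields smooth membranes that form a prescribed conical point in finite time.
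\end{abstract}

\section{Introduction}

This paper is concerned with singular solutions of the skew mean curvature flow. An oriented surface in $\R^4$, parametrized by $F(t,\cdot)$, follows this flow when
\begin{equation}\label{SMCF}
(\partial_tF)^\perp=JH.
\end{equation}
Here $H$ is the trace of the second fundamental form, and $J$ is the rotation of the normal plane given by $Jv\cdot w=\det(e_1,e_2,v,w)$, with $(e_1,e_2)$ a positive orthonormal tangent basis. Equation \eqref{SMCF} is the localized induction approximation for a vortex membrane (\cite{Sh},\cite{Kh}) and the expected law of motion of Gross--Pitaevskii vortices (\cite{Je}). It is Hamiltonian, the energy being the area (\cite{HaVi}). It makes sense for submanifolds of codimension two of any dimension $d$. For $d=1$ it is the binormal flow, which Hasimoto transformed into the cubic Schr\"odinger equation (\cite{Ha}).\\

For $d\geq2$ the second fundamental form $A$ solves a quasilinear Schr\"odinger equation. The flow is invariant under $F\mapsto\lambda^{-1}F(\lambda^2t,\cdot)$, so for surfaces the critical space for $A$ is $L^2$. Local well-posedness is known for smooth data (\cite{SoSu},\cite{So},\cite{Li}) and for $A\in H^s$, $s>d/2$ (\cite{HT1},\cite{HT2}). Recently Shao, Zhang and Zhou reached a critical Besov space for small data and $d\geq3$ (\cite{SZZ1}). For surfaces they showed that the small data problem is well-posed, among limits of smooth flows, down to $s=(\sqrt{89}-7)/10$, and not below (\cite{SZZ2}).

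The data that are themselves invariant under scaling are the cones. None of these results applies to them, even if they are smooth and nearly flat: $|A|$ behaves like $1/|x|$, and fails to be in $L^2$ both at the vertex and at infinity.\\

For curves the evolution of cones is well understood. Guti\'errez, Rivas and Vega proved that a corner is resolved by a smooth self-similar solution (\cite{GRV}), and these solutions are the basis of the theory of filaments with corners (see \cite{BV}). Their profile solves an ordinary differential equation. In higher dimensions one has the products of these curves with a linear space, and the collapsing products of spheres found by Khesin and Yang for $d\geq3$ (\cite{KhYa}). For the mean curvature flow, Ilmanen constructed expanders out of general cones by minimizing a weighted area (\cite{Il}). As far as we know, the corresponding existence problem for \eqref{SMCF} has been open, even for small cones. Our purpose is to settle it for all conical surfaces in $\R^4$.\\

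The family $\sqrt t\,F$ solves \eqref{SMCF} if and only if $H=-\frac12JF^\perp$. Define $[a,b,c]\in\R^4$ by $[a,b,c]\cdot v=\det(a,b,c,v)$, and denote by $F_1,F_2$ the partial derivatives of $F$. In conformal coordinates the equation becomes
\begin{equation}\label{P}
\Delta F=-\tfrac12[F_1,F_2,F],\qquad |F_1|=|F_2|,\quad F_1\cdot F_2=0.
\end{equation}
We call \emph{profile} a proper smooth map $F:\C\to\R^4$ that solves \eqref{P}. A profile is real analytic, and it is an immersion away from isolated branch points. We denote by $\Sigma$ the oriented surface it parametrizes, seen as a current, and by $\mu$ its area measure counted with multiplicity. We set $\Sigma_t=\sqrt t\,\Sigma$, with area measure $\mu_t$.

Given an oriented rectifiable Jordan curve $\Gamma\subset\mathbb S^3$, let $\cone=\{r\omega: r\geq0,\ \omega\in\Gamma\}$, oriented so that $\cone\cap B_1$ has boundary $\Gamma$. We say that a profile \emph{issues from} $\cone$ if, as $t\to0^+$, $\Sigma_t\to\cone$ as currents and $\mu_t$ converges weakly to the area measure $\|\cone\|$. Finally, to a 2-form $\psi$ we associate the vector field $X_\psi$ such that $d\psi=\det(X_\psi,\cdot,\cdot,\cdot)$.

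\begin{theorem}\label{th1}
Let $\Gamma\subset\mathbb S^3$ be any oriented rectifiable Jordan curve, of length $L$. There exists a profile that issues from the cone $\cone$ over $\Gamma$. For all $t,r>0$ and all smooth 2-forms $\psi$ supported in $B_r$,
\begin{equation}\label{rate}
\mu_t(B_r)\leq\tfrac12Lr^2,\qquad |\langle\Sigma_t-\cone,\psi\rangle|\leq Lr^2\,t\,\|DX_\psi\|_\infty .
\end{equation}
More generally, from the cone over any integral 1-cycle of $\mathbb S^3$ issues a locally finite sum of profiles.
\end{theorem}

When the curve is smooth we can describe all such solutions at infinity. We write $\kappa$ for the curvature vector of $\Gamma$ in $\mathbb S^3$.

\begin{theorem}\label{th2}
Let $\Gamma$ be smooth and embedded, and let $F$ be any profile that issues from $\cone$.
\begin{enumerate}
\item[(i)] There is a finite constant $\Xi\geq\int_\Gamma|\kappa|^2$ such that
\begin{equation}\label{area}
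\mu(B_r)=\tfrac12Lr^2-\Xi\, r^{-2}+o(r^{-2})\quad\text{as }r\to\infty,
\end{equation}
and for all $t>0$ and $\Lambda>1$
\begin{equation}\label{will}
\lim_{r\to\infty}\int_{\Sigma_t\cap\{r\leq|x|<\Lambda r\}}|H|^2=\Xi\log\Lambda.
\end{equation}
\item[(ii)] $F$ is an embedding over the complement of a ball. In particular it has finitely many branch points. Moreover $\Sigma_t$ lies within distance $C\sqrt t$ of $\cone$.
\item[(iii)] There is a $C^\infty$-neighborhood of the great circles such that, if $\Gamma$ belongs to it, $F$ is an embedding.
\end{enumerate}
\end{theorem}

Equation \eqref{P} prescribes the mean curvature through the 3-form $\det(x,\cdot,\cdot,\cdot)$. This form is not closed, so the usual variational methods do not apply. Both proofs rest instead on the orthogonality $x\cdot H=0$, the counterpart of the identity $|\chi(t,s)|^2=s^2+4a^2t$ for the self-similar curves of \cite{GRV}. It gives the profiles the monotonicity formula of minimal surfaces, and it prevents bubbling however large $H$ is. We can then solve a Plateau problem in every ball by degree theory, and let the radius go to infinity as in \cite{Il}. Degree arguments for minimal discs with boundary on a convex surface go back to Tomi and Tromba (\cite{ToTr}), and for large self-similar solutions of the Navier--Stokes equations to Jia and \v Sver\'ak (\cite{JiSv}).

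For Theorem \ref{th2} we combine monotonicity with a calibration carried by an approximate solution, in the spirit of the stability estimate of Jerrard and Smets (\cite{JeSm}). This gives the decay in \eqref{area}, which is just enough to apply Simon's form of the Li--Yau inequality (\cite{Si}).

\begin{remark}
Theorem \ref{th1} includes knotted curves, and cones that are singular away from the vertex. If $\Gamma$ is a spherical polygon, $\cone$ is a polyhedral corner, and its edges disappear instantly.
\end{remark}

\begin{remark}
At $t=0$ the integral in \eqref{will} equals $\log\Lambda\int_\Gamma|\kappa|^2$. So the Willmore energy per logarithmic scale at infinity is constant for $t>0$, and is at least its initial value. We do not know whether the inequality is strict for every non-flat cone.
\end{remark}

\begin{remark}
We make no claim of uniqueness. Outside the case (iii) we do not exclude branch points or self-intersections, both of which occur for the classical Plateau problem in $\R^4$. The proofs use conformal coordinates and are restricted to $d=2$.
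\end{remark}

In \S\ref{sectbounds} we collect the area and gradient bounds that follow from \eqref{P}. With them we prove Theorem \ref{th1} in \S\ref{sectth1} and Theorem \ref{th2} in \S\ref{sectth2}. We close with an observation on the formation of singularities.

\section{Area and gradient bounds for the profiles}\label{sectbounds}

We write $B_r(x_0)$ for balls of $\R^4$, $B_r=B_r(0)$, $D_\rho=\{z\in\C:|z|<\rho\}$ and $D=D_1$. Integrals over a surface are taken with respect to area, with multiplicity. The unit tangent 2-vector is $\tau=e_1\wedge e_2$, and $\dv$ is the tangential divergence. We identify 2-vectors and 2-forms.

By a \emph{solution} we mean a non-constant $C^2$ map that solves \eqref{P} on a plane domain. This notion is invariant under holomorphic changes of variable. The right-hand side of \eqref{P} is orthogonal to $F$, hence
\begin{equation}\label{sub}
\Delta|F|^2=2|\nabla F|^2.
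\end{equation}
Solutions are analytic by elliptic regularity. By \cite{HaWi}, near each point
$$F(z)-F(z_0)=\Re\big(c(z-z_0)^m\big)+o(|z-z_0|^m),$$
with the corresponding expansion for $\nabla F$, where $m\geq1$, $c\in\C^4\setminus\{0\}$ and $c\cdot c=0$. The branch points are those with $m\geq2$, and they are isolated. Let $m(x_0)$ be the sum of the exponents $m$ over the preimages of $x_0$.

Suppose that $F$ is proper over an open set $U\subset\R^4$. Then $\delta^{-2}\mu(B_\delta(x_0))\to\pi m(x_0)$ as $\delta\to0$, for $x_0\in U$, and $F$ is an embedding over $U$ if and only if $m\leq1$ in $U$. Multiplying \eqref{P} by $X\circ F$ we get, for vector fields $X$ with compact support in $U$,
\begin{equation}\label{W}
\int_\Sigma\dv X=-\int_\Sigma X\cdot H=\frac12\int_\Sigma\det(e_1,e_2,x,X).
\end{equation}

\begin{lemma}\label{lemmamono}
Let $F$ be a solution that is proper over $U$. If $\overline{B_\rho}\subset U$ and $0<\delta<\rho$, then
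\begin{equation}\label{mono}
\frac{\mu(B_\rho)}{\rho^2}-\frac{\mu(B_\delta)}{\delta^2}=\int_{\Sigma\cap B_\rho\setminus B_\delta}\frac{|x^\perp|^2}{|x|^4}.
\end{equation}
If $\overline{B_\rho(x_0)}\subset U$, then
\begin{equation}\label{simon}
\pi\, m(x_0)\leq\frac{\mu(B_\rho(x_0))}{\rho^2}+\frac1{16}\int_{\Sigma\cap B_\rho(x_0)}|H|^2.
\end{equation}
\end{lemma}

\begin{proof}
We follow \cite{Si}. Put $y=x-x_0$ and use in \eqref{W}, after smoothing, the field $X=(\max(|y|,\delta)^{-2}-\rho^{-2})_+\,y$. This gives
$$\frac{2\mu(B_\delta(x_0))}{\delta^2}-\frac{2\mu(B_\rho(x_0))}{\rho^2}+2\int_{\Sigma\cap\{\delta<|y|<\rho\}}\frac{|y^\perp|^2}{|y|^4}=-\int_\Sigma X\cdot H.$$
For $x_0=0$ the right-hand side vanishes and we have \eqref{mono}. In general $|X\cdot H|\leq2|y^\perp|^2|y|^{-4}+\frac18|H|^2$ on $\delta<|y|<\rho$, and the region $|y|<\delta$ contributes $O(\delta)$. Letting $\delta\to0$ we get \eqref{simon}.
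\end{proof}

Since $|H|\leq|x|/2$, it follows from \eqref{simon} that there is $c(r)>0$ such that
\begin{equation}\label{lower}
\mu(B_1(x_0))\geq c(r)
\end{equation}
whenever $|x_0|\leq r$, $x_0$ is in the image of $F$, and $F$ is proper over $B_1(x_0)$.

\begin{lemma}\label{lemmagrad}
Let $F\in C^2(D_{2\rho};\R^N)$ satisfy \eqref{sub}, $|F|\leq M$ and $|\Delta F|\leq M|\nabla F|^2$. Then $|\nabla F|\leq C(M,N)/\rho$ on $D_\rho$.
\end{lemma}

\begin{proof}
By scaling we take $\rho=1$. If the lemma fails, there are such maps $F^n$ for which the maximum of $(\frac32-|z|)|\nabla F^n(z)|$, attained at $z_n$, tends to infinity. The maps $G^n(z)=F^n(z_n+z/|\nabla F^n(z_n)|)$ satisfy $|\nabla G^n|\leq2$ and $|\Delta G^n|\leq4M$ on discs that exhaust $\C$. A subsequence converges in $C^1_{loc}$ to a bounded map $G$ with $|\nabla G(0)|=1$ and $\Delta|G|^2=2|\nabla G|^2$. This is impossible, because a bounded subharmonic function on $\C$ is constant.
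\end{proof}

Finally, let $S$ be any oriented surface and $\psi$ a compactly supported 2-form whose support does not meet the boundary of $\sqrt t\,S$. Cartan's formula gives
\begin{equation}\label{dil}
\frac d{dt}\langle\sqrt t\,S,\psi\rangle=\frac1{2t}\langle\sqrt t\,S,\iota_xd\psi\rangle=-\frac1{2t}\int_{\sqrt tS}Jx^\perp\cdot X_\psi .
\end{equation}
For a profile we have $H=-\frac1{2t}Jx^\perp$ on $\Sigma_t$. Therefore
\begin{equation}\label{weak}
\frac d{dt}\langle\Sigma_t,\psi\rangle=-\int_{\Sigma_t}\dv X_\psi,
\end{equation}
which is the weak form of \eqref{SMCF} introduced in \cite{Je}.

\section{Proof of Theorem \ref{th1}}\label{sectth1}

\subsection{The result in a ball}
In this subsection $\Gamma$ is smooth and embedded, and $\gamma:\mathbb T=\R/2\pi\mathbb Z\to\mathbb S^3$ is a positive parametrization of constant speed.

\begin{lemma}\label{lemmaplateau}
For every $R>0$ there is a solution $F\in C^1(\overline D)$, with $|F|<R$ in $D$, that maps $\partial D$ diffeomorphically onto $R\Gamma$, preserving the orientation. It satisfies $\mu(B_r)\leq\frac12Lr^2$ for all $r>0$.
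\end{lemma}

\begin{proof}
We add two dimensions in order to unknot $\Gamma$. For $\lambda\in[0,1]$ let
$$\gamma_\lambda(\theta)=\big(\lambda\gamma(\theta),\sqrt{1-\lambda^2}\,e^{i\theta}\big)\in\mathbb S^5\subset\R^4\times\C.$$
These are embeddings of constant speed $a_\lambda>0$, and they form a compact set in $C^\infty$. We look for a conformal map $F=(u,v):\overline D\to\R^4\times\C$ with
\begin{equation}\label{Plambda}
\Delta F=N_\lambda(F):=-\frac{\lambda R^2}2\big([u_1,u_2,u],0\big),\qquad F(e^{i\theta})=\gamma_\lambda(\sigma(\theta)),
\end{equation}
where $\sigma(\theta)=\theta+\varphi(\theta)$ is unknown. Note that $N_\lambda(F)$ is orthogonal to $F$, $F_1$ and $F_2$. For $\lambda=1$ we have $v=0$, and $Ru$ solves \eqref{P}.\smallskip

\emph{Step 1: a fixed point formulation.} Let $\mathcal X$ be the space of pairs $(w,\varphi)\in C^{1,1/2}(\overline D;\R^6)\times C^{1,1/2}(\mathbb T)$ such that $w=0$ on $\partial D$ and $\varphi(2\pi j/3)=0$ for $j=0,1,2$. To such a pair we associate $F=w+h$, where $h$ is the harmonic extension of $\gamma_\lambda\circ\sigma$, and $b=\gamma_\lambda'\circ\sigma$. With $\mathcal H$ the Hilbert transform and $|\partial_\theta|=\mathcal H\partial_\theta$, we have on $\partial D$
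$$b\cdot h_r=b\cdot\mathcal H(b\sigma')=a_\lambda^2|\partial_\theta|\varphi+b\cdot[\mathcal H,b]\sigma'.$$
The kernel of the commutator is bounded by $C\|b\|_{C^1}$, and its derivative in $\theta$ by $C\|b\|_{C^1}|\theta-\theta'|^{-1}$. Hence $\|[\mathcal H,b]f\|_{C^{3/4}}\leq C\|b\|_{C^1}\|f\|_\infty$.

Let $\Pi$ be the projection that removes the Fourier modes $0,\pm1$. For $0<\alpha<1$, $\Pi|\partial_\theta|$ is an isomorphism from the $C^{1,\alpha}$ functions vanishing at the three points onto $\Pi C^\alpha$. So we can define $K_\lambda(w,\varphi)=(\tilde w,\tilde\varphi)\in\mathcal X$ by
$$\Delta\tilde w=N_\lambda(F),\qquad a_\lambda^2\,\Pi|\partial_\theta|\tilde\varphi=-\Pi\big(b\cdot[\mathcal H,b]\sigma'+b\cdot\tilde w_r\big).$$
The map $K$ is continuous in $(\lambda,w,\varphi)$, and it sends bounded sets to bounded sets of $C^{2,1/2}\times C^{1,3/4}$. Thus it is a compact homotopy. Its fixed points are the solutions of \eqref{Plambda} for which $q:=b\cdot F_r$ is a trigonometric polynomial of degree at most one.\smallskip

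\emph{Step 2: fixed points with $\sigma'\geq0$ are conformal.} Since $\Delta F\cdot F_z=0$, the function $\Phi=z^2F_z\cdot F_z$ is holomorphic. It is continuous on $\overline D$ and vanishes to second order at $0$. On $\partial D$,
$$4\Phi=|F_r|^2-|F_\theta|^2-2i\sigma'q.$$
Therefore $\sigma'q$ is orthogonal to the modes $0,\pm1$, and in particular $\int\sigma'q^2=0$. As $\sigma'\geq0$ and $\int\sigma'=2\pi$, we get $q=0$. Then $\Phi$ is real on $\partial D$, so $\Phi\equiv0$ and $F$ is conformal.

By \eqref{sub} and Hopf's lemma, $|F|<1$ in $D$ and $F\cdot F_r>0$ on $\partial D$. Hence
\begin{equation}\label{bd}
a_\lambda\sigma'=|F_\theta|=|F_r|>0,\qquad\int_D|\nabla F|^2=\int_{\partial D}F\cdot F_r\leq2\pi a_\lambda .
\end{equation}

\emph{Step 3: these fixed points are bounded in $\mathcal X$.} The curves $\gamma_\lambda$ are uniformly embedded. So \eqref{bd}, the three point condition and the Courant--Lebesgue lemma give a common modulus of continuity for the boundary values (\cite[Chapter 4]{DHS}).

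We shall use the following boundary estimate. Near the curve take tubular coordinates $(y_1,y')$, with $y_1$ the parameter of the nearest point of the curve. In these coordinates $|\Delta y|\leq C|\nabla F|^2$ in $D$, while on $\partial D$ we have $y'=0$ and, since $q=0$, $\partial_ry_1=0$. By the $W^{2,p}$ estimates for the Dirichlet and Neumann problems, a bound on $|\nabla F|$ implies a local $C^{1,3/4}$ bound up to the boundary. The same is true for the maps obtained by dilating the disc.

It is then enough to bound $|\nabla F|$. Suppose that $M_n=\max|\nabla F^n|\to\infty$, the maximum being attained at $z_n$. By Lemma \ref{lemmagrad}, $1-|z_n|\leq C/M_n$. So a subsequence of $F^n(z_n+z/M_n)$ converges, locally in $C^1$ up to the boundary, to a non-constant conformal map $G$ on a half-plane. We have $|G|\leq1$ and $\Delta|G|^2=2|\nabla G|^2$, with $|G|=1$ on the boundary line. By Hopf's lemma the normal derivative of $G$ does not vanish on that line. But $G$ is constant there, because the boundary values of the $F^n$ are equicontinuous. This contradicts conformality.\smallskip

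\emph{Step 4: the degree.} Let $\mathcal U=\{(w,\varphi)\in\mathcal X:\|(w,\varphi)\|<M,\ \sigma'>0\}$. For $M$ large, Steps 2 and 3 show that no $K_\lambda$ has a fixed point on $\partial\mathcal U$. For $\lambda=0$, a fixed point in $\mathcal U$ has $u=0$, and $v$ is a conformal automorphism of $D$ that fixes three boundary points. Thus $(0,0)$ is the only one.

For $\lambda=0$ we have $\tilde w=0$ and $b\cdot h_r=\Im(e^{-i\sigma}|\partial_\theta|e^{i\sigma})$. The linearization of this expression at $\varphi=0$ is the Fourier multiplier $\frac12(|k+1|+|k-1|)-1$, which equals $|k|-1\neq0$ for $|k|\geq2$. So $I-DK_0(0,0)$ is invertible, and the Leray--Schauder degree of $I-K_0$ on $\mathcal U$ is $\pm1$. Therefore $K_1$ has a fixed point in $\mathcal U$.

By \eqref{bd} the area of $Ru$ is at most $\frac12LR^2$. The bound for smaller radii follows from \eqref{mono}.
\end{proof}

We complete this disc by the exterior part of the cone, as is done for minimal surfaces in \cite{EWW}:
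$$\widehat\Sigma=\Sigma+\cone\llcorner(\R^4\setminus B_R).$$
This is a cycle, and its area in $B_r$ is at most $\frac12Lr^2$ for all $r$.

\begin{lemma}\label{lemmatrace}
For all $t>0$ and all smooth 2-forms $\psi$ supported in $B_r$,
$$|\langle\sqrt t\,\widehat\Sigma-\cone,\psi\rangle|\leq2Lr^2\,t\,\|DX_\psi\|_\infty .$$
\end{lemma}

\begin{proof}
The left-hand side tends to zero with $t$, since $\widehat\Sigma-\cone$ has finite mass. We apply \eqref{dil} to $\widehat\Sigma$. The conical part does not contribute, as $x^\perp=0$ on it. So, with $\mathbf n$ the outer conormal of the disc,
$$\frac d{dt}\langle\sqrt t\,\widehat\Sigma,\psi\rangle=\int_{\Sigma_t}H\cdot X_\psi=-\int_{\Sigma_t}\dv X_\psi+\int_{\partial\Sigma_t}X_\psi\cdot\mathbf n .$$
The first term is at most $Lr^2\|DX_\psi\|_\infty$. The second vanishes unless $R\sqrt t<r$. In that case $\partial\Sigma_t$ has length at most $Lr$, and $|X_\psi|\leq r\|DX_\psi\|_\infty$.
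\end{proof}

\subsection{The result in the whole space}
Let now $\Gamma$ be a rectifiable Jordan curve. We mollify an arclength parametrization, project on $\mathbb S^3$ and make a small generic perturbation. This gives smooth embedded curves $\Gamma_n$, with lengths $L_n\to L$, whose cones converge to $\cone$ as currents. Let $F^n$ be given by Lemma \ref{lemmaplateau} for $\Gamma_n$ and $R=n$.

Take $\psi$ with $\langle\cone,\psi\rangle=1$ in Lemma \ref{lemmatrace}, and $t$ small and fixed. We see that for large $n$ all the discs meet a fixed ball $B_{r_0}$. Put $r_1=r_0+1$. After an automorphism of $D$ and a dilation, $F^n$ is defined on a disc $D_{\rho_n}$ with $\rho_n>1$, and
\begin{equation}\label{norm}
|F^n(0)|\leq r_0,\qquad\max_{|z|\leq1}|F^n|=r_1.
\end{equation}

\begin{lemma}\label{lemmalimit}
We have $\rho_n\to\infty$, and a subsequence of $F^n$ converges in $C^\infty_{loc}(\C)$ to a profile $F$.
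\end{lemma}

\begin{proof}
For $h\geq0$ let $f=\min(\log_+(|F^n|/r_1),h)$, which vanishes on $D$. By conformality and the area bound,
$$\int|\nabla f|^2\leq\int_{\Sigma^n\cap\{r_1<|x|<r_1e^h\}}|x|^{-2}\leq L_n(\tfrac12+h).$$
By the Cauchy--Schwarz inequality, the mean $\bar f(\rho)$ of $f$ on $|z|=\rho$ satisfies
$$\bar f(\rho)^2\leq\frac{\log\rho}{2\pi}\int|\nabla f|^2.$$
With $h=\log(n/r_1)$ we have $\bar f(\rho_n)=h$, and therefore $\rho_n\to\infty$.

Next let $1\leq\rho\leq\rho_n/2$ and $h=\log(\max_{|z|\leq\rho}|F^n|/r_1)$. By the maximum principle $f$ takes the value $h$ on every circle of radius between $\rho$ and $2\rho$. On one of these circles the square of the oscillation of $f$ is at most $C\int|\nabla f|^2$. Hence $h^2\leq C(1+h)\log(2\rho)$, and the $F^n$ are locally uniformly bounded. By Lemma \ref{lemmagrad} and elliptic estimates, a subsequence converges in $C^\infty_{loc}$ to a map $F$ that solves \eqref{P}. It is not constant, by \eqref{norm}, and $\mu(B_r)\leq\frac12Lr^2$ by Fatou's lemma.

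It remains to see that $F$ is proper. By \eqref{sub} and Liouville's theorem, $\max_{|z|=\rho}|F|\to\infty$. Fix $r$. The function $\min(|F|,r+2)$ has finite Dirichlet integral, so its oscillation tends to zero along some sequence of circles with radii going to infinity. Thus $|F|>r+1$ on all but finitely many of these circles. Suppose that the annulus between two consecutive ones contains a point with $|F|\leq r$. Then \eqref{lower}, applied to the restriction of $F$ to this annulus, shows that it contributes at least $c(r)$ to $\mu(B_{r+1})$. This can happen only finitely many times, so $\{|F|\leq r\}$ is compact.
\end{proof}

We now show that no part of the cone has been lost in the limit. We need the following fact (\cite[4.2.25]{Fe}): an integral 1-cycle is a countable sum of oriented rectifiable Jordan curves, whose lengths add up to its mass. In particular, if the restriction of a Jordan curve to a Borel set is a cycle, it is either zero or the whole curve.

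\begin{lemma}\label{lemmaident}
The profile $F$ issues from $\cone$.
\end{lemma}

\begin{proof}
Along a subsequence the cycles $\widehat\Sigma^n$ converge to a current $T$, and their area measures to a measure $\hat\mu$ with $\hat\mu(B_r)\leq\frac12Lr^2$. By Lemma \ref{lemmatrace}, $\sqrt t\,T\to\cone$ as $t\to0$. Since $F^n\to F$ in $C^1$ on every disc, we have
$$\|T-\Sigma\|\leq\hat\mu-\mu.$$

Take any sequence $t_j\to0$. By the Federer--Fleming compactness theorem, along a subsequence $\Sigma_{t_j}$ converges to a locally integral cycle $S$. We may also assume that the correspondingly rescaled measures $\mu$ and $\hat\mu-\mu$ converge to measures $\nu$ and $\nu'$. Then
$$\|\cone\|\leq\|S\|+\|\cone-S\|\leq\nu+\nu',\qquad(\nu+\nu')(B_r)\leq\tfrac12Lr^2=\|\cone\|(B_r).$$
So all these inequalities are equalities, and $\nu=\|S\|$. As $\cone$ has multiplicity one and $S$ has integer multiplicity, $S$ is the restriction of $\cone$ to a Borel set.

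For almost every $r$ the slice of $S$ by $\partial B_r$ is a cycle, hence it is zero or $r\Gamma$. Thus $S=\cone\llcorner\{|x|\in I\}$ for some set $I\subset(0,\infty)$. On the other hand \eqref{mono} gives $\nu(B_r)=cr^2$ for all $r$, with $c=\lim_{\rho\to\infty}\rho^{-2}\mu(B_\rho)>0$. Differentiating in $r$, we find that the indicator function of $I$ equals $2c/L$ almost everywhere. Therefore $I$ has full measure, $S=\cone$ and $\nu=\|\cone\|$.
\end{proof}

The bounds \eqref{rate} follow from \eqref{mono} and \eqref{weak}.

Finally, write an integral 1-cycle as a sum of Jordan curves $\Gamma_i$, with lengths $L_i$ adding up to its mass, and take a profile $\Sigma^i$ for each of them. If $\Sigma^i$ meets $B_r$, then $\frac12L_i(r+1)^2\geq c(r)$ by \eqref{lower} and \eqref{rate}. Hence $\sum_i\Sigma^i$ is locally finite. By \eqref{rate} and dominated convergence it issues from the given cone. This ends the proof of Theorem \ref{th1}.

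\section{Proof of Theorem \ref{th2}}\label{sectth2}

\subsection{Behavior of the profile at infinity}
Let $\gamma_0:\mathbb T\to\mathbb S^3$ be a positive parametrization of $\Gamma$ of constant speed $a$. All the constants and thresholds in this subsection are uniform with respect to the profile, and with respect to $\gamma_0$ in a compact set of $C^\infty$ embeddings.

Far from the origin, we expect the section of $\Sigma$ at radius $r$ to be given by the binormal flow of $\Gamma$ in $\mathbb S^3$ at time $r^{-2}$. We start with the corresponding approximate solution.

\begin{lemma}\label{lemmaapprox}
There is a smooth family of embeddings $\gamma(\epsilon,\cdot):\mathbb T\to\mathbb S^3$, $0\leq\epsilon\leq\epsilon_0$, with $\gamma(0,\cdot)=\gamma_0$ and of length $L+O(\epsilon^3)$, such that the surface $\widetilde\Sigma$ parametrized by $Y(s,\theta)=e^s\gamma(e^{-2s},\theta)$ satisfies
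$$H+\tfrac12Jx^\perp=O(|x|^{-5}).$$
\end{lemma}

\begin{proof}
Let $V(\gamma)=[\gamma,\gamma_\theta,\gamma_{\theta\theta}]/|\gamma_\theta|^3$. For a curve on the sphere $V=J_0\kappa$, where $J_0$ is the rotation $J$ attached to the oriented plane $(\gamma,\gamma_\theta)$. The curve
$$\bar\gamma=\gamma_0+\epsilon V(\gamma_0)+\tfrac12\epsilon^2DV(\gamma_0)V(\gamma_0)$$
satisfies $\bar\gamma_\epsilon=V(\bar\gamma)+O(\epsilon^2)$ in every $C^k$ norm. Since $V(\bar\gamma)\perp\bar\gamma$, we have $|\bar\gamma|=1+O(\epsilon^3)$, and $\gamma=\bar\gamma/|\bar\gamma|$ also satisfies $\gamma_\epsilon=V(\gamma)+O(\epsilon^2)$. Since $V$ is orthogonal to $\gamma_\theta$ and $\gamma_{\theta\theta}$, we get $|\gamma_\theta|=a+O(\epsilon^3)$.

With $r=e^s$ and $\epsilon=r^{-2}$ we compute
$$Y_s=r(\gamma-2\epsilon\gamma_\epsilon),\qquad Y_\theta=r\gamma_\theta,\qquad Y_{ss}=r(\gamma+4\epsilon^2\gamma_{\epsilon\epsilon}).$$
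The induced metric is $r^2(ds^2+|\gamma_\theta|^2d\theta^2+O(\epsilon^2))$. Therefore
$$H=r^{-1}\big(\kappa^\perp+O(\epsilon^2)\big),\qquad\tfrac12x^\perp=r^{-1}\gamma_\epsilon^\perp=r^{-1}\big((J_0\kappa)^\perp+O(\epsilon^2)\big).$$
The normal plane of $\widetilde\Sigma$ makes an angle $O(\epsilon)$ with that of $(\gamma,\gamma_\theta)$. So the projection from one to the other is an orientation preserving isometry up to $O(\epsilon^2)$, and $(J_0\kappa)^\perp=J(\kappa^\perp)+O(\epsilon^2)$. We conclude that $JH-\frac12x^\perp=O(r^{-1}\epsilon^2)$.
\end{proof}

Let $\widetilde\Sigma_t=\sqrt t\,\widetilde\Sigma$ and $\mathcal A=\{e^{-2}\leq|x|\leq e^2\}$. For $\beta\geq0$ we consider the following two properties, for $t$ small:
\begin{align*}
(V_\beta)\qquad&\Big|\int_{\Sigma_t}G(x,\tau)-\int_{\widetilde\Sigma_t}G(x,\tau)\Big|\leq Ct^\beta,\\
(N_\beta)\qquad&|\langle\Sigma_t-\widetilde\Sigma_t,\psi\rangle|\leq Ct^\beta.
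\end{align*}
Here $G$ is a smooth function and $\psi$ a smooth 2-form, both vanishing for $x\notin\mathcal A$. The constants are required to be uniform on bounded subsets of $C^\infty$.

Since the profile issues from $\cone$, \eqref{mono} gives for the area defect
\begin{equation}\label{defp}
p(s):=L-2e^{-2s}\mu(B_{e^s})=2\int_{\Sigma\setminus B_{e^s}}\frac{|x^\perp|^2}{|x|^4}.
\end{equation}
Thus $p$ is non-increasing and $0\leq p\leq L$. Fix $g\in C_c^\infty(-1,1)$ with $g\geq0$ and $\int g=1$, and let $P(s)=\int g(s'-s)p(s')\,ds'$. Then
\begin{equation}\label{pP}
p(s+1)\leq P(s)\leq p(s-1).
\end{equation}

\begin{lemma}\label{lemmadecay}
Properties $(V_2)$ and $(N_{5/2})$ hold. Moreover, for $s$ large,
\begin{equation}\label{ode}
(e^{4s}P)'\leq Ce^{-s}.
\end{equation}
\end{lemma}

\begin{proof}
We argue by a bootstrap that starts from $(V_0)$, which is the area bound.\smallskip

\emph{Step 1: $(V_\beta)$ implies $(N_{\beta+1})$ for $\beta\leq2$.} By \eqref{dil} and Lemma \ref{lemmaapprox}, $\widetilde\Sigma_t$ satisfies \eqref{weak} up to an error $O(t^2)$. We apply $(V_\beta)$ to $G=\dv X_\psi$, which is a polynomial in $\tau$, and get
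$$\Big|\frac d{dt}\langle\Sigma_t-\widetilde\Sigma_t,\psi\rangle\Big|\leq Ct^\beta.$$
Both surfaces tend to $\cone$ as $t\to0$, so it is enough to integrate.\smallskip

\emph{Step 2: a differential inequality.} Write $\omega=x/|x|$. Let $\zeta:\mathbb S^3\to[0,1]$ be smooth, equal to $1$ near $\Gamma$, and supported in a thin tubular neighborhood of $\Gamma$. For $|x|$ large and $\omega$ in this neighborhood, let $\mathbf t(x)$ be the unit tangent of $\gamma(|x|^{-2},\cdot)$ at the point nearest to $\omega$. It is orthogonal to $\omega$. We define the unit 2-vector $\xi=\omega\wedge\mathbf t$ and the excess
$$\mathbf e(x,\tau)=1-\zeta(\omega)\,\xi\cdot\tau .$$
Since $|\xi\cdot\tau|\leq(1-|\omega^\perp|^2)^{1/2}$, we have
\begin{equation}\label{half}
\mathbf e\geq\tfrac12|\omega^\perp|^2.
\end{equation}
For a function $f$ on $\Sigma$ put $\mathcal M[f](s)=\int_\Sigma g(\log|x|-s)\,|x|^{-2}f$. Differentiating the two expressions of $p$ in \eqref{defp} we obtain
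$$\mathcal M[1]=L-P-\tfrac12P',\qquad\mathcal M[|\omega^\perp|^2]=-\tfrac12P'.$$

Assume $(N_\beta)$ with $0<\beta\leq3$, and let $t=e^{-2s}$. Then $\mathcal M[\zeta\xi\cdot\tau](s)=\langle\Sigma_t,\psi_t\rangle$, where
$$\psi_t(x)=g(\log|x|)\,|x|^{-2}\,\zeta(\omega)\,\xi(x/\sqrt t)$$
is bounded in $C^\infty$. As $\xi\cdot(Y_s\wedge Y_\theta)=r^2|\gamma_\theta|$, the quantity $\langle\widetilde\Sigma_t,\psi_t\rangle$ is an average of the lengths of the curves $\gamma(\epsilon,\cdot)$ with $\epsilon\simeq t$. So it equals $L+O(t^3)$, and
$$\mathcal M[\zeta\xi\cdot\tau]=L+\eta(s),\qquad|\eta(s)|\leq Ce^{-2\beta s}.$$
Therefore
\begin{equation}\label{Me}
\mathcal M[\mathbf e]=-P-\tfrac12P'-\eta .
\end{equation}
By \eqref{half} this is at least $-\frac14P'$. Hence $P'+4P\leq-4\eta$, that is
\begin{equation}\label{odebeta}
(e^{4s}P)'\leq Ce^{(4-2\beta)s}.
\end{equation}

\emph{Step 3: $(N_\beta)$ implies $(V_{\beta'})$, $\beta'=\min(\beta,2)$, for $0<\beta\leq3$, $\beta\neq2$.} Integrating \eqref{odebeta} gives $P(s)\leq Ce^{-2\beta's}$. By \eqref{pP} the same bound holds for $p$, and so for $P'$. Then \eqref{Me} gives it for $\mathcal M[\mathbf e]$. We integrate over $[s-3,s+3]$ and rescale, to get
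\begin{equation}\label{excess}
\int_{\Sigma_t\cap\mathcal A}\mathbf e(x/\sqrt t,\tau)\leq Ct^{\beta'}.
\end{equation}
On $\widetilde\Sigma_t\cap\mathcal A$ we have $\zeta=1$ and $|\tau-\xi(x/\sqrt t)|=O(t)$. So the same integral over $\widetilde\Sigma_t$ is $O(t^2)$.

Given $G$, we define a 2-form $\psi$ by
$$\psi(x)\cdot\tau=\zeta\Big(G(x,\xi)\,\xi\cdot\tau+\nabla_\tau G(x,\xi)\cdot\big(\tau-(\xi\cdot\tau)\xi\big)\Big),\qquad\xi=\xi(x/\sqrt t).$$
For unit $\tau$ we have $1-\xi\cdot\tau=\frac12|\tau-\xi|^2$. Taylor's formula then gives
$$|G-\psi\cdot\tau|\leq C\big((1-\zeta)+\zeta(1-\xi\cdot\tau)\big)=C\,\mathbf e(x/\sqrt t,\tau).$$
The forms $\psi$ are bounded in $C^\infty$, so $(V_{\beta'})$ follows from $(N_\beta)$ and \eqref{excess}.\smallskip

Summarizing, we have the chain
$$(V_0)\Rightarrow(N_1)\Rightarrow(V_1)\Rightarrow(N_2)\Rightarrow(N_{3/2})\Rightarrow(V_{3/2})\Rightarrow(N_{5/2})\Rightarrow(V_2),$$
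and \eqref{ode} is \eqref{odebeta} with $\beta=5/2$.
\end{proof}

\subsection{The result on smooth cones}
As $P\geq0$, \eqref{ode} shows that $e^{4s}P(s)$ has a finite limit, for every choice of $g$. If $g$ is supported in $(0,\delta)$, then $p(s+\delta)\leq P(s)\leq p(s)$, so
$$\limsup_{s\to\infty}e^{4s}p(s)\leq e^{4\delta}\liminf_{s\to\infty}e^{4s}p(s).$$
Hence $e^{4s}p(s)$ has a finite limit, which we call $2\Xi$. This is \eqref{area}. Since $|H|=\frac12|x^\perp|$, \eqref{defp} gives
\begin{equation}\label{Hp}
\int_{\Sigma\cap\{e^{s_1}\leq|x|<e^{s_2}\}}|H|^2=-\frac18\int_{s_1}^{s_2}e^{4s}\,dp=-\frac18\Big[e^{4s}p\Big]_{s_1}^{s_2}+\frac12\int_{s_1}^{s_2}e^{4s}p\,ds .
\end{equation}
This yields \eqref{will} for $t=1$, and then for all $t>0$ by scale invariance.

For $X$ supported in $\{1<|x|<e\}$, \eqref{W} and $(V_2)$ give
$$\int_\cone H\cdot X=\lim_{t\to0}\int_{\Sigma_t}H\cdot X\leq\Xi^{1/2}\|X\|_{L^2(\cone)}.$$
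On the cone $H=\kappa/|x|$, so $\Xi\geq\int_\Gamma|\kappa|^2$, and (i) is proved.\\

The point of \eqref{will} is that the Willmore energy cannot concentrate in thin shells. Choose $\delta\in(0,\frac12)$ so small that
$$\sup_{|x_0|=1}\|\cone\|\big(\overline{B_\delta(x_0)}\big)\leq\tfrac54\pi\delta^2,\qquad\Xi\log\frac{1+\delta}{1-\delta}<4\pi.$$
Then for $t$ small and all $|x_0|=1$,
\begin{equation}\label{smallW}
\mu_t(B_\delta(x_0))\leq\tfrac32\pi\delta^2,\qquad\frac1{16}\int_{\Sigma_t\cap B_\delta(x_0)}|H|^2\leq\frac\pi4 .
\end{equation}
Inequality \eqref{simon} is scale invariant. It follows that $m<2$ outside a ball, so $F$ is an embedding there. The branch points are isolated and lie in a compact set, hence they are finitely many.

Next let $x_0\in\Sigma_t$ with $|x_0|=1$, and let $\rho=\min(\delta,\frac12\dist(x_0,\cone))$. We may assume $\rho>0$. By \eqref{simon} and \eqref{smallW}, $\mu_t(B_\rho(x_0))\geq\frac34\pi\rho^2$. We apply $(V_2)$ to a smooth function $G(x)$ with $0\leq G\leq C\dist(x,\cone)^2$, and $G\geq\dist(x,\cone)^2$ for $\frac12\leq|x|\leq\frac32$. Its integral over $\widetilde\Sigma_t$ is $O(t^2)$, so
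$$\tfrac34\pi\rho^4\leq\int_{\Sigma_t}G\leq Ct^2.$$
For $t$ small this gives $\dist(x_0,\cone)\leq C\sqrt t$. After rescaling, it says that $\dist(\cdot,\cone)$ is bounded on $\Sigma$. This proves (ii).

\subsection{The result on nearly flat cones}
By rotation invariance it is enough to consider curves $\Gamma_n$ that converge in $C^\infty$ to the unit circle of the $(x_1,x_2)$-plane, and profiles $F^n$ issuing from their cones. We have to show that $F^n$ is an embedding for $n$ large. We denote this plane by $\cone_0$ and its 2-vector by $\tau_0$. Recall that Lemma \ref{lemmadecay} is uniform in $n$. Since $V$ vanishes on great circles, $\widetilde\Sigma^n_t\to\cone_0$ smoothly in $\mathcal A$, uniformly for $t$ small.

Let $\chi$ be a smooth, radial, non-increasing function, equal to $1$ on $B_1$ and supported in $B_2$. The form
$$\psi=\chi\,dx_1\wedge dx_2-d(\chi x_1dx_2)=-x_1\,d\chi\wedge dx_2$$
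is supported in $\mathcal A$. Since $\Sigma^n_t$ is a cycle, $(N_{5/2})$ gives
$$\liminf_{n\to\infty}\int_{\Sigma^n_t}\chi\,\tau\cdot\tau_0=\liminf_{n\to\infty}\,\langle\Sigma^n_t,\psi\rangle\geq\int_{\cone_0}\chi-Ct^{5/2}.$$
On the other hand $\int_{\Sigma_t^n}\chi\leq\frac{L_n}{2\pi}\int_{\cone_0}\chi$, by the area bound. We subtract and rescale, with $R=t^{-1/2}$:
$$\limsup_{n\to\infty}\int_{\Sigma^n\cap B_R}|\tau-\tau_0|^2\leq CR^{-3}.$$
The left-hand side is non-decreasing in $R$, so it vanishes for every $R$.

Now we use \eqref{W} with $X=\chi(x/R)(0,0,-x_4,x_3)$. Replacing $\tau$ by $\tau_0$ changes both sides by $o(1)$. The left-hand side then vanishes, and the right-hand side becomes $\frac12\int_{\Sigma^n}\chi(x/R)(x_3^2+x_4^2)$. Since $|x^\perp|\leq(x_3^2+x_4^2)^{1/2}+C|x||\tau-\tau_0|$, we obtain
\begin{equation}\label{core}
\int_{\Sigma^n\cap B_R}|H|^2=\frac14\int_{\Sigma^n\cap B_R}|x^\perp|^2\to0\quad\text{for every }R.
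\end{equation}
By \eqref{ode} and \eqref{pP}, $p_n(\log R)\leq CR^{-4}$. Together with \eqref{defp} and \eqref{core}, this shows that $p_n(s)\to0$ for every $s$. Integrating \eqref{ode} from a large $s_1$, we get
$$\limsup_{n\to\infty}\ \sup_{s\geq s_1+1}e^{4s}p_n(s)\leq Ce^{-s_1}.$$
In view of \eqref{Hp} and $(V_2)$, we can therefore fix $R_1$ such that, for $n$ large and all $|x_0|\geq R_1$, the ball of center $x_0$ and radius $\rho=|x_0|/2$ satisfies
$$\mu^n(B_\rho(x_0))\leq\tfrac32\pi\rho^2,\qquad\frac1{16}\int_{\Sigma^n\cap B_\rho(x_0)}|H|^2\leq\frac\pi4 .$$
By \eqref{simon}, $m(x_0)<2$ at these points. For $|x_0|\leq R_1$ we take $\rho=10R_1$ in \eqref{simon}. The area bound and \eqref{core} give
$$\pi\,m(x_0)\leq\Big(\frac{11}{10}\Big)^2\frac{L_n}2+o(1)<2\pi .$$
So $F^n$ is an embedding for $n$ large, and Theorem \ref{th2} is proved.

\section{An observation about the formation of singularities}

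Reversing the orientation of a surface changes $J$ into $-J$, and hence reverses time in \eqref{SMCF}. Given a rectifiable Jordan curve $\Gamma$, let $\Sigma$ be a profile issuing from $\cone$, and $\Sigma'$ a profile issuing from the same cone with the opposite orientation. We define
$$\Sigma_t=\begin{cases}\sqrt t\,\Sigma,&t>0,\\ \cone,&t=0,\\ \sqrt{-t}\,\Sigma'\ \text{ with the opposite orientation},&t<0.\end{cases}$$
For $t\neq0$ this family solves \eqref{SMCF} away from the branch points. The currents and the area measures are continuous at $t=0$, and the right-hand side of \eqref{weak} is bounded. So \eqref{weak} holds on the whole real line, in the sense of distributions. In other words, every such cone is a singularity that the flow can form and then go through, with no loss of area.

Suppose now that $\Gamma$ is smooth and close to a great circle, without being one. By Theorem \ref{th2} (iii), $\Sigma_t$ is a properly embedded analytic plane for every $t\neq0$. By Theorem \ref{th2} (i) the profiles have $\Xi>0$, so they are not minimal. Hence the maximum of $|H|$ on any neighborhood of the origin is at least $c|t|^{-1/2}$ for small $t\neq0$. We thus obtain classical embedded solutions of \eqref{SMCF} that develop an isolated conical point in finite time, with any prescribed nearly flat smooth cone, and that are smooth and embedded again immediately afterwards.

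\begin{thebibliography}{99999}

\bibitem{BV} V.~Banica and L.~Vega, The initial value problem for the binormal flow with rough data, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 48} (2015).

\bibitem{DHS} U.~Dierkes, S.~Hildebrandt and F.~Sauvigny, {\it Minimal surfaces}, Grundlehren der mathematischen Wissenschaften 339, Springer, 2010.

\bibitem{EWW} T.~Ekholm, B.~White and D.~Wienholtz, Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$, {\it Ann. of Math.} {\bf 155} (2002), 209--234.

\bibitem{Fe} H.~Federer, {\it Geometric measure theory}, Springer, 1969.

\bibitem{GRV} S.~Guti\'errez, J.~Rivas and L.~Vega, Formation of singularities and self-similar vortex motion under the localized induction approximation, {\it Comm. Partial Differential Equations} {\bf 28} (2003), 927--968.

\bibitem{HaVi} S.~Haller and C.~Vizman, Non-linear Grassmannians as coadjoint orbits, {\it Math. Ann.} {\bf 329} (2004), 771--785.

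\bibitem{HaWi} P.~Hartman and A.~Wintner, On the local behavior of solutions of non-parabolic partial differential equations, {\it Amer. J. Math.} {\bf 75} (1953), 449--476.

\bibitem{Ha} H.~Hasimoto, A soliton on a vortex filament, {\it J. Fluid Mech.} {\bf 51} (1972), 477--485.

\bibitem{HT1} J.~Huang and D.~Tataru, Local well-posedness of the skew mean curvature flow for small data in $d\geq2$ dimensions, {\it Arch. Ration. Mech. Anal.} {\bf 248} (2024).

\bibitem{HT2} J.~Huang and D.~Tataru, Local well-posedness of the skew mean curvature flow for large data, preprint, 2025.

\bibitem{Il} T.~Ilmanen, Lectures on mean curvature flow and related equations, {\it ArXiv} 2601.21952.

\bibitem{Je} R.~L.~Jerrard, Vortex filament dynamics for Gross--Pitaevsky type equations, {\it Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} {\bf 1} (2002), 733--768.

\bibitem{JeSm} R.~L.~Jerrard and D.~Smets, On the motion of a curve by its binormal curvature, {\it J. Eur. Math. Soc.} {\bf 17} (2015), 1487--1515.

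\bibitem{JiSv} H.~Jia and V.~\v Sver\'ak, Local-in-space estimates near initial time for weak solutions of the Navier--Stokes equations and forward self-similar solutions, {\it Invent. Math.} {\bf 196} (2014), 233--265.

\bibitem{Kh} B.~Khesin, Symplectic structures and dynamics on vortex membranes, {\it Mosc. Math. J.} {\bf 12} (2012), 413--434.

\bibitem{KhYa} B.~Khesin and C.~Yang, Higher-dimensional Euler fluids and Hasimoto transform: counterexamples and generalizations, {\it ArXiv} 1902.08834.

\bibitem{Li} Z.~Li, Global and local theory of skew mean curvature flows, {\it ArXiv} 2010.14011.

\bibitem{SZZ1} J.~Shao, Z.~Zhang and Y.~Zhou, Global well-posedness in the critical Besov space of the skew mean curvature flow in $\R^d$: $d\geq3$, {\it ArXiv} 2611.39286.

\bibitem{SZZ2} J.~Shao, Z.~Zhang and Y.~Zhou, A sharp regularity threshold for the skew mean curvature flow of surfaces near a plane, {\it ArXiv} 2612.50586.

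\bibitem{Sh} B.~N.~Shashikanth, Vortex dynamics in $\R^4$, {\it J. Math. Phys.} {\bf 53} (2012), 013103.

\bibitem{Si} L.~Simon, Existence of surfaces minimizing the Willmore functional, {\it Comm. Anal. Geom.} {\bf 1} (1993), 281--326.

\bibitem{So} C.~Song, Local existence and uniqueness of skew mean curvature flow, {\it ArXiv} 1904.03822.

\bibitem{SoSu} C.~Song and J.~Sun, Skew mean curvature flow, {\it ArXiv} 1502.04525.

\bibitem{ToTr} F.~Tomi and A.~J.~Tromba, Extreme curves bound embedded minimal surfaces of the type of the disc, {\it Math. Z.} {\bf 158} (1978), 137--145.

\end{thebibliography}
\end{document}
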